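# Gromov's ℓ^p-cohomology conjecture for amenable groups in degree one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the reduced first $\ell^p$-cohomology of every countable amenable group vanishes for all $1<p<\infty$, as conjectured by Gromov. More generally, a locally compact group with non-compact amenable radical has zero reduced first $L^p$-cohomology unless it is a non-unimodular amenable hyperbolic group. We deduce that countable groups with non-zero reduced first $\ell^p$-cohomology are properly proximal. We also prove Gromov's conjecture in all degrees for polycyclic groups and, more generally, for elementary amenable groups of type $FP_\infty$.

## 1. Introduction

Throughout, $1<p<\infty$. Groups are locally compact and second countable, with left Haar measure $|\cdot|$ and modular function $\Delta$. For $f:G\to\mathbb R$ put
$$\rho(g)f(x)=f(xg),\qquad b_f(g)=f-\rho(g)f,\qquad \lambda_f(g)=\|b_f(g)\|_p .$$
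Let $D^p(G)$ be the space of measurable $f$ for which $b_f$ is a continuous map $G\to L^p(G)$. It carries the seminorms $\sup_Q\lambda_f$, for $Q$ compact. Let $D^p_0(G)$ be the closure of $L^p(G)+\mathbb R$. The reduced first $L^p$-cohomology is
$$\overline H{}^1_p(G)=D^p(G)/D^p_0(G)\cong \overline H{}^1(G,L^p(G)).$$
For a finitely generated group, it vanishes exactly when every $p$-harmonic function of finite $p$-energy on the Cayley graph is constant.

### Previous results

Cheeger and Gromov [CG] proved that reduced $\ell^2$-cohomology vanishes in all degrees for groups with an infinite amenable normal subgroup. Their proof uses von Neumann dimension. Gromov [Gr, §8.A₁] conjectured that the vanishing for infinite amenable groups holds for all $1<p<\infty$. The main known cases are the following.

* The conjecture holds in all degrees for groups with infinite centre or infinite FC-centre, under finiteness assumptions (Gromov [Gr], Kappos [Ka]).
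* It holds in degree one for groups with controlled Følner sequences, including polycyclic groups (Tessera [Te]; see Thom [Th] for more general coefficients).
* It holds in degree one for $p\le2$, and for all $p$ for Liouville groups and various extensions and wreath products (Gournay [G1, G2]; see also [G3]).

The degree-one case is still recorded as a conjecture in [OTY, §5].

For connected Lie groups, and algebraic groups over local fields of characteristic zero, Cornulier and Tessera [CT], extending Pansu [Pa] and [Te], proved that $\overline H{}^1_p\ne0$ for some $p$ exactly when the group is non-elementary hyperbolic. Their proof uses the structure theory of these groups.

### New results

The *amenable radical* is the largest closed amenable normal subgroup. As in [CT], an element $\xi$ *contracts* a closed normal subgroup $H$ if there is a compact $U\subset H$ such that every compact $K\subset H$ satisfies $\xi^nK\xi^{-n}\subset U$ for all large $n$.

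**Theorem A.** *Let $G$ have non-compact amenable radical, and suppose that $\overline H{}^1_p(G)\neq0$. Then $G$ is not unimodular and $H=\ker\Delta$ is non-compact. Moreover, some $\xi\in G$ contracts $H$, and $\langle\xi\rangle\ltimes H$ is closed and cocompact in $G$.*

Compact groups have no first cohomology, so the following is immediate.

**Corollary B (Gromov's conjecture in degree one).** *For all $1<p<\infty$, we have $\overline H{}^1_p(G)=0$ for every unimodular amenable group $G$, in particular for every countable amenable group. The same holds for every countable group with an infinite amenable normal subgroup.*

The classification of [CT] now extends to all amenable groups.

**Corollary C.** *Let $G$ have non-compact amenable radical. Then $\overline H{}^1_p(G)\ne0$ for some $p$ if and only if $G$ is amenable and non-elementary Gromov-hyperbolic.*

In the exceptional case, [CT, Theorem 7 and the paragraph after it] gives the exact range of $p$. So the vanishing of $\overline H{}^1_p(G)$ is determined for every amenable $G$ and every $p$.

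The next theorem answers [OTY, Problem 5.2]. That paper proves it for finitely generated groups and $p=2$.

**Theorem D.** *A countable group with $\overline H{}^1_p\neq0$ for some $p$ is properly proximal.*

We do not settle the conjecture in higher degrees for arbitrary amenable groups. We do prove it for the following class.

**Theorem E.** *Let $\Gamma$ be a finitely generated amenable group. Suppose that some finite-index subgroup has a non-trivial torsion-free abelian normal subgroup of finite rank. Then $\overline H{}^k(\Gamma,\ell^p\Gamma)=0$ for all $k\ge0$ and $1<p<\infty$.*

The hypothesis holds for infinite, finitely generated, virtually torsion-free solvable groups of finite Hirsch length: take the last non-trivial derived subgroup of a torsion-free subgroup of finite index. Hence it holds for all infinite polycyclic groups and, by the structure theory in [KMN], for all infinite elementary amenable groups of type $FP_\infty$.

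### The main idea

Suppose that a Cayley graph of an amenable group satisfies $|\partial A|\ge2\kappa|A|^\theta$ for all finite $A$, where $\theta<1$. Among the non-empty subsets $F$ of a Følner set, minimise
$$\frac{|\partial F|-\kappa|F|^\theta}{|F|}.$$
A minimiser is still a Følner set. By the concavity of $t^\theta$, it also satisfies an *internal* isoperimetric inequality with exponent $\theta$, with a constant independent of $F$. Translates of such sets exhaust the group. When $\theta>1-1/p$, the resulting uniform Sobolev inequality forces every function with $\ell^p$ gradient to have a single limit at infinity.

Le Coz and Gournay [LG] used minimisers of $|\partial F|/|F|$ to bound Cheeger constants of subgraphs. The concave correction is what gives an inequality that is uniform at all scales inside $F$.

## 2. Approximation

We have $\|\rho(g)v\|_p=\|\rho(g)\|\,\|v\|_p$ with $\|\rho(g)\|=\Delta(g)^{-1/p}$, and
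$$b_f(gh)=b_f(g)+\rho(g)b_f(h).\tag{1}$$
So $\lambda_f$ is symmetric and subadditive on $\ker\Delta$. If $\tau:\mathbb R\to\mathbb R$ is 1-Lipschitz and $f\in D^p(G)$, then $\lambda_{\tau\circ f}\le\lambda_f$, and (1) shows that $\tau\circ f\in D^p(G)$.

**Lemma 2.1.** *Let $f,f_n\in D^p(G)$ satisfy $f-f_n\in D^p_0(G)$ and $\lambda_{f_n}\le C\lambda_f$. If $b_{f_n}(s)\to0$ almost everywhere for each $s\in G$, then $f\in D^p_0(G)$.*

*Proof.* Fix a compact $Q$ and $\varepsilon>0$. Cover $Q$ by finitely many sets $s_i\{\lambda_f<\varepsilon\}$ with $s_i\in Q$. A bounded sequence in $L^p$ that tends to zero almost everywhere tends to zero weakly. By Mazur's lemma, some convex combination $u$ of the $f_n$ has $\lambda_u(s_i)<\varepsilon$ for all $i$. Since $\lambda_u\le C\lambda_f$, (1) gives
$$\sup_Q\lambda_u\le\big(1+C\sup_Q\|\rho\|\big)\varepsilon .$$
Also $f-u\in D^p_0(G)$, and this space is closed. ∎

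The following consequences are standard for graphs; see [HS, G1].

**Lemma 2.2.** *(a) A continuous $f\in D^p(G)$ with a finite limit at infinity lies in $D_0^p(G)$.*

*(b) If all bounded elements of $D^p(G)$ lie in $D^p_0(G)$, then $\overline H{}^1_p(G)=0$.*

*Proof.* Let $\tau_t(a)=\max(-t,\min(a,t))$. For (a), let $m$ be the limit and put $f_n=\tau_{1/n}\circ(f-m)$. Then $f-m-f_n\in C_c(G)$, and Lemma 2.1 applies. For (b), apply Lemma 2.1 with $f_n=f-\tau_n\circ f$. ∎

## 3. Følner sets with a uniform internal isoperimetric inequality

In this section $N$ is non-compact, unimodular and amenable, and $\mu$ is a symmetric probability measure on $N$. For Borel sets and Borel functions put
$$W(A,B)=\int|\{x\in A: xs\in B\}|\,d\mu(s),\qquad P(A)=W(A,N\setminus A),$$
$$\mathcal E(u)=\iint|u(xs)-u(x)|^p\,dx\,d\mu(s).$$
These quantities are invariant under left translation. Unimodularity and the symmetry of $\mu$ give $W(A,B)=W(B,A)$. We make two assumptions.

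* **(I)** There are $\kappa>0$ and $0<\theta<1$ such that $P(A)\ge2\kappa|A|^\theta$ whenever $1\le|A|<\infty$.
* **(S)** On each compact set $K$, Haar measure is at most $C_K\,\mu$ for some constant $C_K$.

**Lemma 3.1.** *Put $\kappa'=\kappa(1-2^{\theta-1})$. For every compact $K\subset N$ and $\varepsilon>0$ there is a Borel set $F$ with $1\le|F|<\infty$ and $|K\setminus F|\le\varepsilon$ such that*
$$W(A,F\setminus A)\ge\kappa'|A|^\theta\qquad\text{whenever }A\subset F,\ \ 1\le|A|\le|F|/2.\tag{2}$$

*Proof.* Let $\eta>0$. Since $N$ is amenable and unimodular, it has right Følner sets. Since $\mu$ is tight, there is $F_0$ of finite positive measure with $P(F_0)\le\eta|F_0|$. We may take $F_0$ compact. Replacing it by a union of disjoint left translates, we may assume $|F_0|\ge1$.

Put $J(A)=P(A)-\kappa|A|^\theta$. By (I), $J(A)\ge P(A)/2$ when $1\le|A|<\infty$.

Start with the trivial partition of $F_0$. Whenever a piece $F$ can be written as $A\sqcup B$ with $|A|,|B|\ge1$ and $J(A)+J(B)<J(F)$, replace it by $A$ and $B$. This process stops, because there are never more than $|F_0|$ pieces. The final pieces $F_i$ satisfy
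$$\sum J(F_i)\le J(F_0)\le\eta\sum|F_i|.$$
So one of them, say $F$, has $J(F)\le\eta|F|$. Hence $P(F)\le2\eta|F|$.

Let $F=A\sqcup B$ with $1\le|A|\le|B|$. As $F$ cannot be split, $J(A)+J(B)\ge J(F)$. Therefore
$$2W(A,B)=P(A)+P(B)-P(F)\ge\kappa\big(|A|^\theta+|B|^\theta-(|A|+|B|)^\theta\big)\ge\kappa(2-2^\theta)|A|^\theta .$$
The last step holds because $(a+b)^\theta-b^\theta$ decreases in $b$. This proves (2).

Finally, by Fubini's theorem and (S),
$$\int_F|K\setminus x^{-1}F|\,dx=\int_K|\{x\in F:xs\notin F\}|\,ds\le C_KP(F)\le2\eta C_K|F|.$$
So $|K\setminus x^{-1}F|\le2\eta C_K$ for some $x$. Take $\eta$ small and replace $F$ by $x^{-1}F$, which preserves (2). ∎

**Theorem 3.2.** *Assume (I) and (S) with $\theta>1-1/p$, and define $q$ by $1/q=\theta-1+1/p$. For every Borel function $u:N\to\mathbb R$ with $\mathcal E(u)<\infty$ there is $m\in\mathbb R$ such that*
$$|\{|u-m|>t\}|\le2+C\big(\mathcal E(u)^{1/p}/t\big)^q\qquad\text{for all }t>0.\tag{3}$$
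*The constant $C$ depends only on $p,\theta,\kappa$.*

*Proof.* We first work on a set $F$ satisfying (2), using the classical level-set method. Let $m_F$ be a median of $u$ on $F$. For $t>0$ put $A_t=\{x\in F:u(x)>m_F+t\}$, so that $|A_t|\le|F|/2$. For $j\ge0$ let
$$I_j=\{t>0:2^j\le|A_t|<2^{j+1}\}.$$
This is an interval, and the nested union $Y_j=\bigcup_{t\in I_j}A_t$ has measure at most $2^{j+1}$.

For given $x$ and $s$, the set of $t$ with $x\in A_t$ and $xs\in F\setminus A_t$ has length at most $|u(xs)-u(x)|$. So (2) and Hölder's inequality give
$$\kappa'2^{j\theta}\operatorname{length}(I_j)\le\int_{I_j}W(A_t,F\setminus A_t)\,dt\le\int\!\!\int_{Y_j}|u(xs)-u(x)|\,dx\,d\mu(s)\le2^{(j+1)(1-1/p)}\mathcal E(u)^{1/p}.$$
Thus $\operatorname{length}(I_j)\le(2/\kappa')2^{-j/q}\mathcal E(u)^{1/p}$.

If $t\in I_j$, then $(0,t]\subset\bigcup_{i\ge j}I_i$. Hence $t\le C_12^{-j/q}\mathcal E(u)^{1/p}$, which gives $|A_t|\le2(C_1\mathcal E(u)^{1/p}/t)^q$. If $t$ lies in no $I_j$, then $|A_t|<1$. Applying the same argument to $-u$, we get
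$$|\{x\in F:|u(x)-m_F|>t\}|\le\Psi(t):=2+4\big(C_1\mathcal E(u)^{1/p}/t\big)^q.\tag{4}$$

By Lemma 3.1, choose sets $F_n$ satisfying (2) with $|K\setminus F_n|\to0$ for every compact $K$. As $|N|=\infty$, there is a compact set of measure greater than $\Psi(1)+1$ on which $u$ is bounded. By (4), for large $n$ it contains a point where $|u-m_{F_n}|\le1$. So the medians are bounded, and we may assume that they converge to some $m$.

For compact $K$ and large $n$,
$$|\{x\in K:|u(x)-m|>2t\}|\le|K\setminus F_n|+\Psi(t).$$
Let $n\to\infty$, and then let $K$ exhaust $N$. ∎

**Remark.** Let $\Gamma$ be finitely generated and amenable, with balls of size at least $cr^D$, where $D>p$. Take $\mu=\sum_{n\ge1}2^{-n}\mu_0^{*n}$, with $\mu_0$ uniform on a finite symmetric generating set. By [CSC], (I) holds with $\theta=1-1/D$. So every $f\in D^p(\Gamma)$ has a limit at infinity, and Lemma 2.2(a) applies. This already proves Corollary B for finitely generated amenable groups of superpolynomial growth.

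## 4. Cocycles with large sublevel sets

Let $N$ be a closed normal subgroup of $G$ contained in $\ker\Delta$. The modular function of a closed normal subgroup is the restriction of $\Delta$, so $N$ is unimodular. For $f\in D^p(G)$ and $r>0$ put
$$B_f(r)=\{h\in N:\lambda_f(h)\le r\},\qquad V_f(r)=|B_f(r)|\in(0,\infty],$$
using the Haar measure of $N$. We normalise measures so that $\int_G\phi=\int_{G/N}\int_N\phi(xh)\,dh\,d(xN)$. Set $d=2p(p+1)$.

**Proposition 4.1.** *Suppose that $N$ is amenable and that $V_f(r)\ge cr^d$ for some $c>0$ and all $r\ge1$. Then $f\in D^p_0(G)$.*

*Proof.* The hypothesis implies that $N$ is non-compact.

**Step 1: smoothing.** We may assume that $f$ is continuous and that, for each compact $K\subset G$,
$$\sup_{s\in K}|f(xs)-f(x)|\to0\qquad(x\to\infty).\tag{5}$$

Indeed, $f$ is locally $p$-integrable by Fubini's theorem. Let $\psi\in C_c(G)$ be a probability density and put $\tilde f(x)=\int f(xg)\psi(g)\,dg$. Then $\tilde f$ is continuous, and $\tilde f-f\in L^p(G)$ by Minkowski's inequality. The functions $\lambda_f$ and $\lambda_{\tilde f}$ differ by a bounded amount on $N$. So $\tilde f$ satisfies the hypothesis, with a smaller $c$.

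To check (5), assume $1\in K$ and put $L=K\operatorname{supp}\psi$. The function $w(y)=\int_{L^{-1}L}|f(yg)-f(y)|^p\,dg$ is integrable on $G$. For $s\in K$,
$$|\tilde f(xs)-\tilde f(x)|\le\|\psi\|_\infty^2\int_{xL}\int_{xL}|f(y)-f(y')|\,dy\,dy'\le C\Big(\int_{xL}w\Big)^{1/p}.$$
The right side tends to zero as $x\to\infty$.

**Step 2: a measure adapted to $f$.** Choose compact symmetric sets $S_j\subset B_f(2^j)$, for $j\ge0$, with $|S_j|\ge c2^{jd}/2$. Since $\lambda_f$ is continuous, we can arrange that every compact subset of $N$ lies in some $S_j$. Let
$$\mu=\sum_{j\ge0}a_j\frac{1_{S_j}(s)\,ds}{|S_j|},\qquad a_j=a\,2^{-j(p+1)},$$
where $a$ makes the total mass one. Then (S) holds, and $\int\lambda_f^p\,d\mu<\infty$.

To check (I), we use the averaging argument of [CSC]. Let $1\le|A|<\infty$. We have $\int_{S_j}|\{x\in A:xs\in A\}|\,ds\le|A|^2$, so
$$P(A)\ge a_j|A|\,(1-|A|/|S_j|).$$
Take the least $j\ge 0$ with $c2^{jd}\ge4|A|$. Then $|S_j|\ge2|A|$ and $2^j\le C|A|^{1/d}$. Hence $P(A)\ge c'|A|^\theta$ with
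$$\theta=1-\frac{p+1}d=1-\frac1{2p}.$$
So Theorem 3.2 applies to $(N,\mu)$.

**Step 3: the limits on cosets agree.** Let $E(x)$ be the energy $\mathcal E$ of the function $h\mapsto f(xh)$ on $N$. It depends only on $xN$, and
$$\int_{G/N}E=\int\lambda_f^p\,d\mu<\infty.$$
Whenever $E(x)<\infty$, Theorem 3.2 gives a constant $m(x)$.

Suppose that $E(x)$ and $E(xs)$ are finite, and let $t>0$. Conjugation by $s$ preserves finiteness of measure in $N$. So, by (3) and (5), all $h\in N$ outside a set of finite measure satisfy
$$|f(xh)-m(x)|\le t,\qquad |f(xs\cdot s^{-1}hs)-m(xs)|\le t,\qquad|f(xhs)-f(xh)|\le t.$$
Thus $|m(x)-m(xs)|\le3t$. As $t$ is arbitrary, all the constants $m(x)$ equal a single number $m$.

**Step 4: $f$ tends to $m$ at infinity.** Suppose instead that $x_i\to\infty$ and $|f(x_i)-m|>2t$ for some $t>0$. Let $\Omega$ be a compact neighbourhood of $1$. The images of the sets $x_i\Omega$ in $G/N$ all have the same positive measure. Since $E$ is integrable, there are $M<\infty$ and $y_i\in x_i\Omega$ with $E(y_i)\le M$ for all $i$.

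Choose a compact $K\subset N$ with $|K|>2+C(M^{1/p}/t)^q$, where $C$ and $q$ are as in (3). By (5), for large $i$ we have $|f-m|>t$ on $x_i\Omega K\supset y_iK$. This contradicts (3) for the function $h\mapsto f(y_ih)$.

Lemma 2.2(a) completes the proof. ∎

## 5. The unimodular case

The remaining growth regime is handled by averaging, in the spirit of [Te].

**Proposition 5.1.** *Let $G$ be unimodular, $N$ a non-compact closed normal subgroup, and $f\in D^p(G)$ bounded. Suppose that $V_f(2r_n)\le C_0V_f(r_n)<\infty$ for some sequence $r_n\to\infty$. Then $f\in D^p_0(G)$.*

*Proof.* Write $\lambda,B,V$ for $\lambda_f,B_f,V_f$. Here $\lambda$ is symmetric and subadditive on all of $G$.

Let conjugation by $s\in G$ multiply the Haar measure of $N$ by $\delta(s)$. For $k\in\mathbb Z$ and large $n$, we have $s^kB(r_n)s^{-k}\subset B(2r_n)$. Hence $\delta(s)^k\le C_0$ for all $k$, and so $\delta(s)=1$.

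Define probability densities on $N$ by
$$\phi_n(h)=Z_n^{-1}(2r_n-\lambda(h))_+,\qquad\phi_n^s(h)=\phi_n(s^{-1}hs).$$
The normalising constant satisfies $Z_n\ge r_nV(r_n)$. So $\|\phi_n\|_\infty\le2/V(r_n)$, which tends to zero because $N$ is non-compact. Since $|\lambda(s^{-1}hs)-\lambda(h)|\le2\lambda(s)$,
$$\|\phi_n^s-\phi_n\|_1\le\frac{2\lambda(s)}{Z_n}\cdot2V(2r_n)\le\frac{4C_0\lambda(s)}{r_n}.\tag{6}$$

Put $f_n(x)=\int_Nf(xh)\phi_n(h)\,dh$. Then $\|f_n-f\|_p\le2r_n$, and
$$f_n(xs)-f_n(x)=\int_N\big(f(xhs)-f(xh)\big)\phi_n^s(h)\,dh+\int_N\big(f(xh)-f(x)\big)(\phi^s_n-\phi_n)(h)\,dh.\tag{7}$$

Suppose that $\lambda(s)\le r_n$. The first term of (7) has $L^p$-norm at most $\lambda(s)$. Wherever $\phi_n^s-\phi_n$ is non-zero we have $\lambda(h)\le4r_n$. So, by (6), the second term has norm at most $16C_0\lambda(s)$. If instead $\lambda(s)>r_n$, then $\lambda_{f_n}(s)\le\lambda(s)+4r_n\le5\lambda(s)$. In both cases $\lambda_{f_n}(s)\le17C_0\lambda(s)$.

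Now fix $s$. For almost every $x$, the function $h\mapsto f(xhs)-f(xh)$ is in $L^p(N)$. Also $\|\phi_n^s\|_{p/(p-1)}\le\|\phi_n\|_\infty^{1/p}\to0$. So the first term of (7) tends to zero almost everywhere. The second tends to zero uniformly, by (6) and the boundedness of $f$. Lemma 2.1 applies. ∎

**Proof of Theorem A: $G$ is not unimodular.** Suppose that $G$ is unimodular. Let $N$ be its amenable radical and let $f\in D^p(G)$ be bounded.

If $V_f(2r)\ge2^dV_f(r)$ for all large $r$, infinite values allowed, then Proposition 4.1 applies. Otherwise $V_f(2r_n)<2^dV_f(r_n)$ along a sequence $r_n\to\infty$. These values are then finite, and Proposition 5.1 applies.

In either case $f\in D^p_0(G)$. Lemma 2.2(b) gives $\overline H{}^1_p(G)=0$, contrary to the hypothesis. ∎

This proves Corollary B.

## 6. The non-unimodular case

**End of the proof of Theorem A.** Let $R$ be the amenable radical, $H=\ker\Delta$ and $N=R\cap H$. If $N$ were compact, then $R$ would be compact-by-abelian, hence unimodular. That would give $R=N$, which is impossible since $R$ is non-compact. So $N$, and hence $H$, is non-compact.

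Take $f\in D^p(G)\setminus D^p_0(G)$ and $\xi\in G$ with $\eta:=\|\rho(\xi)\|<1$. Following [Pa] and [CT, Lemmas 2.1 and 2.3], replace $f$ by
$$f+\sum_{n\ge0}\rho(\xi)^n(\rho(\xi)f-f).$$
The series converges in $L^p$, so the class of $f$ is unchanged, and now $\rho(\xi)f=f$. Dropping the subscript $f$, we obtain $b(\xi g\xi^{-1})=\rho(\xi)b(g)$. Thus
$$\lambda(\xi g\xi^{-1})=\eta\,\lambda(g)\qquad(g\in G).\tag{8}$$

*Claim 1: every $B(r)=\{h\in N:\lambda(h)\le r\}$ is compact.*

If one of these sets is non-compact, then by (8) all of them are. In that case $B(1)\supset B(1/2)B(1/2)$ contains infinitely many disjoint left translates of a neighbourhood of $1$ in $N$. So $V(r)=\infty$ for $r\ge1$. Proposition 4.1 gives $f\in D^p_0(G)$, a contradiction.

*Claim 2: the set $Q=\{g\in G:\lambda(g)\le1,\ \eta\le\|\rho(g)\|\le1\}$ is compact.*

Suppose not. Each closed set $\xi^nQ\xi^{-n}$ is then non-compact. So there are $g_n\to\infty$ with $\lambda(g_n)\le\eta^n$ and $\eta\le\|\rho(g_n)\|\le1$.

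Fix $h\in N$ and put $h_n=g_nhg_n^{-1}\in N$. Applying (1) to $h_ng_n=g_nh$ gives
$$\|b(h_n)-\rho(g_n)b(h)\|_p=\|b(g_n)-\rho(h_n)b(g_n)\|_p\le2\eta^n.$$
Hence $\lambda(h_n)$ is bounded, and $(h_n)$ is relatively compact by Claim 1. It follows that the sequence $\rho(g_n)b(h)$ is relatively compact in $L^p(G)$.

This sequence tends to zero weakly, because $g_n\to\infty$ and $\|\rho(g_n)\|\le1$. So it tends to zero in norm. But its terms have norm at least $\eta\lambda(h)$. Therefore $\lambda$ vanishes on the non-compact group $N$, contradicting Claim 1.

We can now conclude. By (8), every compact $K\subset H$ satisfies $\xi^nK\xi^{-n}\subset Q\cap H$ for large $n$. So $\xi$ contracts $H$.

The subgroup $H\langle\xi\rangle=\Delta^{-1}(\Delta(\xi)^{\mathbb Z})$ is closed, and it is the semidirect product $\langle\xi\rangle\ltimes H$. Given $g\in G$, choose $k$ with $\eta\le\|\rho(g\xi^k)\|\le1$. For large $n$, the element $\xi^n(g\xi^k)\xi^{-n}$ lies in $Q$, by (8). It also lies in $g\xi^kH$, since $G/H$ is abelian. Hence $G=QH\langle\xi\rangle$, and $H\langle\xi\rangle$ is cocompact. ∎

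**Proof of Corollary C.** We use two published results.

* A locally compact group is amenable and non-elementary hyperbolic if and only if it has the form $\mathbb Z\ltimes H$ or $\mathbb R\ltimes H$, where $H$ is non-compact and contracted by the element $1$ [CCMT, Theorem A].
* Such a group $\mathbb Z\ltimes H$ has $\overline H{}^1_p\ne0$ for all large $p$ [CT, Theorem 7 and the paragraph after it].

If $\overline H{}^1_p(G)\ne0$, then by Theorem A and the first result, $G$ has a closed, normal, cocompact subgroup that is amenable and non-elementary hyperbolic. So $G$ has both properties. The converse follows from the two results and the quasi-isometry invariance of $\overline H{}^1_p$ [CT, Appendix B]. ∎

## 7. Proper proximality

Let $\Gamma$ be countably infinite and let $X=\beta\Gamma\setminus\Gamma$, with its left and right $\Gamma$-actions. By [BIP, Theorem 4.3], $\Gamma$ fails to be properly proximal exactly when the right-invariant part of $C(X)^{**}$ has a left-invariant state. In that case there is a left-invariant mean $M$ on the bounded right-invariant Borel functions on $X$.

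**Proof of Theorem D.** Assume that such a mean $M$ exists. Let $f\in D^p(\Gamma)$ and write $b=b_f$, $\lambda=\lambda_f$. We show that $f\in D_0^p(\Gamma)$.

Let $\omega\in X$. If $\lim_\omega\lambda<\infty$, let $v(\omega)$ be the weak limit of $b(g)$ along $\omega$, and put $\nu(\omega)=\|v(\omega)\|_p$. Otherwise put $\nu(\omega)=\infty$.

The vectors $b(gs)-b(g)=\rho(g)b(s)$ are bounded and tend weakly to zero as $g\to\infty$. So $v$ and $\nu$ are right-invariant. By (1),
$$v(s\omega)=b(s)+\rho(s)v(\omega)\ \text{ when }\nu(\omega)<\infty,\qquad\nu(\omega)-\lambda(s)\le\nu(s\omega)\le\nu(\omega)+\lambda(s).\tag{9}$$

For $A\subset\Gamma$ and $0\neq u\in\ell^p\Gamma$, put $q_A(u)=\|1_Au\|_p^p/\|u\|_p^p$. Then
$$q_A(\rho(s)u)=q_{As}(u),\qquad|q_A(u)-q_A(u')|\le2p\,\|u-u'\|_p/\|u\|_p.$$
Define $Q_A(\omega)=q_A(v(\omega))$ if $0<\nu(\omega)<\infty$, and $Q_A(\omega)=\lim_\omega q_A(b(g))$ if $\nu(\omega)=\infty$.

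The coordinates of $v$ are continuous on each clopen set $X\cap\overline{\{\lambda\le r\}}$, so $\nu$ and $Q_A$ are Borel. The estimate above shows that $Q_A$ is right-invariant, and that
$$|Q_A(s\omega)-Q_{As}(\omega)|\le2p\lambda(s)/\nu(\omega)\qquad\text{if }\nu(\omega)>\lambda(s).\tag{10}$$

Consider the decreasing limit
$$\sigma(A)=\lim_{r\to\infty}M(1_{\{\nu>r\}}Q_A).$$
This is a finitely additive measure on $\Gamma$. By (9), (10) and the invariance of $M$, it satisfies $\sigma(As)=\sigma(A)$.

If $\sigma(\Gamma)>0$, then $\Gamma$ is amenable, and $f\in D^p_0(\Gamma)$ by Corollary B.

If $\sigma(\Gamma)=0$, choose $r$ with $M(1_{\{\nu\le r\}})>1/2$. For every $s$ there is then $\omega$ with $\nu(\omega)\le r$ and $\nu(s\omega)\le r$. By (9), $\lambda(s)\le2r$. So the affine isometric action $u\mapsto b(s)+\rho(s)u$ on $\ell^p\Gamma$ has a bounded orbit. By uniform convexity it has a fixed point $u$. Then $f-u$ is constant, and again $f\in D^p_0(\Gamma)$. ∎

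## 8. Vanishing in all degrees

Let $\Gamma$ be infinite and finitely generated, with a left-invariant word metric. Let $C^k$ be the space of functions $c:\Gamma^{k+1}\to\mathbb R$ for which all the seminorms
$$\|c\|_r=\Big(\sum_{\operatorname{diam}\{x_0,\dots,x_k\}\le r}|c(x_0,\dots,x_k)|^p\Big)^{1/p}$$
are finite. With the simplicial coboundary $\delta$, this is the homogeneous bar complex with coefficients in $\ell^p\Gamma$. Its reduced cohomology $\overline H{}^k(\Gamma,\ell^p\Gamma)$ is a quasi-isometry invariant [BR].

Gromov's argument for groups with infinite centre uses translations of bounded displacement. The next lemma needs bounded displacement only on the members of a finite cover.

**Lemma 8.1.** *Let $S$ be a finite set, and let $T_{v,n}$, for $v\in S$ and $n\in\mathbb N$, be bijections of $\Gamma$. Assume the following.*

1. *The maps $T_{v,n}$ are uniformly Lipschitz, and $T_{v,n}(x)\to\infty$ as $n\to\infty$, for each $v$ and $x$.*
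2. *For each $r$ there are sets $U_v\subset\Gamma$, preserved by all the maps $T_{w,n}$, such that every set of diameter at most $r$ lies in some $U_v$, and each $T_{v,n}$ has bounded displacement on $U_v$.*

*Then $\overline H{}^k(\Gamma,\ell^p\Gamma)=0$ for all $k$.*

*Proof.* The case $k=0$ is clear. Let $k\ge1$, let $c\in C^k$ be a cocycle, and let $\Phi$ be a continuous functional on $C^k$ vanishing on coboundaries. By the Hahn–Banach theorem, it suffices to prove $\Phi(c)=0$. Choose $r$ with $|\Phi|\le C\|\cdot\|_r$, and take the corresponding sets $U_v$.

Let $T=T_{v,n}$. Since $T$ is injective and Lipschitz, the pullback $T^*$ is a continuous cochain map. For $e\in C^k$ define
$$(he)(x_0,\dots,x_{k-1})=1_{U_v}(x_0)\sum_{i=0}^{k-1}(-1)^ie(x_0,\dots,x_i,Tx_i,\dots,Tx_{k-1}).$$
Since $T$ has bounded displacement on $U_v$, we have $he\in C^{k-1}$.

If $e$ is a cocycle, the usual prism identity shows that the cocycle
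$$e'=(T^*-1)e-\delta he$$
vanishes on $U_v^{k+1}$. If $e$ vanishes on $U_w^{k+1}$, so does $e'$, because $T$ preserves $U_w$.

Write $S=\{1,\dots,m\}$ and apply this operation once for each $v$. For any $n_1,\dots,n_m$, it follows that
$$(T^*_{m,n_m}-1)\cdots(T^*_{1,n_1}-1)c\tag{11}$$
is cohomologous to a cocycle vanishing on every $U_v^{k+1}$. That cocycle has $\|\cdot\|_r=0$. So $\Phi$ vanishes on (11).

For every $e\in C^k$, condition 1 shows that $T_{v,n}^*e$ is bounded in $\|\cdot\|_r$ and tends to zero pointwise. Since $p>1$, this gives $\Phi(T^*_{v,n}e)\to0$. Let $n_m\to\infty$ in (11), then $n_{m-1}\to\infty$, and so on. We obtain $\Phi(c)=0$. ∎

**Proof of Theorem E.** We may pass to finite-index subgroups. So let $A\ne1$ be a torsion-free abelian normal subgroup of $\Gamma$ of finite rank.

**Step 1: a number field.** By the Tits alternative, the image of $\Gamma$ in $GL(A\otimes\mathbb Q)$ is virtually solvable. Pass to a finite-index subgroup, and intersect $A$ with it, so that this image has connected solvable Zariski closure. By the Lie–Kolchin theorem, $[\Gamma,\Gamma]$ has a non-zero fixed subspace in $A\otimes\mathbb Q$. Choose a minimal non-zero $\Gamma$-invariant subspace $Y$ of it.

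The $\mathbb Q$-algebra generated by $\Gamma$ in $\operatorname{End}(Y)$ is commutative and acts irreducibly. So it is a number field $\mathbf K$, and $\dim_{\mathbf K}Y=1$. Identify $Y$ with $\mathbf K$ in such a way that $1\in\mathbf K$ belongs to $A$.

Conjugation is given by a homomorphism $\chi:\Gamma\to\mathbf K^\times$. The ring $R=\mathbb Z[\chi(\Gamma)]$, viewed additively, is a normal subgroup of $\Gamma$ contained in $A$. The homomorphism $\chi$ is trivial on $R$.

**Step 2: a lattice.** Let $S$ consist of the archimedean places of $\mathbf K$ and the finitely many other places $v$ at which $|\chi|_v$ is non-trivial. The integral closure of $R$ in $\mathbf K$ is the ring $\mathcal O_S$ of $S$-integers.

The ring $\mathcal O_S$ is finitely generated and integral over $R$, so it is a finite $R$-module. As $\mathbb QR=\mathbf K$, we get $j\mathcal O_S\subset R$ for some integer $j\ge1$. Hence $R$ has finite index in $\mathcal O_S$. It is therefore a cocompact lattice in $\mathbf K_S=\prod_{v\in S}\mathbf K_v$.

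Choose a map $y\mapsto[y]$ from $\mathbf K_S$ to $R$ such that $y-[y]$ stays in a fixed compact set.

**Step 3: the maps.** For $a\in\mathbf K_S$ define
$$T_a(\gamma)=\gamma\cdot[\chi(\gamma)^{-1}a].$$
This map is a translation on each coset of $R$, so it is a bijection. Clearly $T_a(\gamma)\to\infty$ as $a\to\infty$.

For a generator $s$, writing $y=\chi(\gamma)^{-1}a$, we have
$$T_a(\gamma)^{-1}T_a(\gamma s)=s\cdot\big([\chi(s)^{-1}y]-\chi(s)^{-1}[y]\big).$$
The element in parentheses lies in $R$, and in a compact subset of $\mathbf K_S$ independent of $y$. So it takes finitely many values, and the maps $T_a$ are uniformly Lipschitz.

For each $v\in S$, choose $a_{v,n}\to\infty$ in the factor $\mathbf K_v\subset\mathbf K_S$, and put $T_{v,n}=T_{a_{v,n}}$. Condition 1 of Lemma 8.1 holds.

**Step 4: the cover.** Given $r$, let $L$ be the maximum of $|\chi(s)|_v$ over $v\in S$ and elements $s$ of length at most $r$. Put
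$$U_v=\{\gamma:|\chi(\gamma)|_v\ge1/L\}.$$
These sets are unions of cosets of $R$, so every $T_a$ preserves them.

By the product formula, $\prod_{v\in S}|\chi(\gamma)|_v=1$. So each $\gamma$ has $|\chi(\gamma)|_v\ge1$ for some $v\in S$, and the $r$-ball about $\gamma$ then lies in $U_v$.

Finally, for $a\in\mathbf K_v$, the elements $\chi(\gamma)^{-1}a$ with $\gamma\in U_v$ form a bounded set. So $T_a$ has bounded displacement on $U_v$. Condition 2 holds, and Lemma 8.1 completes the proof. ∎
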